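# The Complexity of Optimal Stopping and Impulse Control of Multi-dimensional Jump Diffusions in Finite Time Horizon

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how much work is needed to solve finite-horizon impulse control problems for jump diffusions in high dimension. It first proves that optimal stopping is free of the curse of dimensionality. For any Markov chain that can be simulated, the value of a bounded stopping problem with $N$ steps can be computed to accuracy $\varepsilon$ with work $(N/\varepsilon)^C$, where $C$ is an absolute constant. It then shows that impulse control of a jump diffusion with at most $r\le\infty$ interventions can be solved with work $(\Lambda/\varepsilon)^{C\min\{r,\log(1/\varepsilon)\}}$. Here $\Lambda$ bounds the data, and the set of impulses is assumed to have polynomial covering numbers. Finally, it proves that this exponent is optimal up to the constant $C$.

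## 1. Introduction

The subject of this paper is the impulse control problem (2.2) for the $n$-dimensional jump diffusion (2.1), together with the optimal stopping problem (2.3) from which it is built. We ask how much work is needed to find the value and a nearly optimal strategy when $n$ is large.

Impulse control arises whenever each intervention carries a fixed cost, as in inventory management, portfolio selection and real options [4, 21]. Explicit solutions are rare beyond one dimension, so the value function is usually characterized by a quasi-variational inequality. Chen and Guo [7] treated the dynamic programming principle (DPP), the viscosity characterization and $W^{(2,1),p}_{loc}$ regularity in a single finite-horizon framework, following [9, 14]. See [2, 10, 18] for further regularity results. The viscosity characterization justifies grid methods such as [1], but the size of a grid is exponential in $n$.

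Simulation avoids the grid. Its difficulty is that the DPP nests one conditional expectation for each time step. Random trees [5, 19] cost an exponential in the number of steps. The estimators of [24] and the neural network approximations of [13] are efficient when the number of steps is fixed, whereas in continuous time it must grow as $\varepsilon\to0$. Multilevel Picard methods [17] have polynomial cost for semilinear equations. Their bounds grow exponentially with the Lipschitz constant of the nonlinearity, so they lose this property when an obstacle is penalized. The closest earlier work is that of Goldberg and Chen [12]. Their method for optimal stopping is independent of the dimension and polynomial in the horizon for each fixed $\varepsilon$, but its cost is exponential in a power of $1/\varepsilon$.

To the best of our knowledge, no method was known to be polynomial in both the dimension and the accuracy, even for a single stopping decision. This gap motivates the paper.

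**Our Results.**

(i) First, optimal stopping can be solved with polynomial work (Theorem 4.1). No density, ellipticity or smoothness is needed, and the state space is arbitrary, so path-dependent costs are included.

The proof halves the error repeatedly, at a bounded multiplicative cost for each halving. Subtracting a subsolution leaves a smaller stopping problem, an idea that comes from martingale duality [8, 16, 22]. Estimating only the corrections is in the spirit of multilevel and variance-reduced methods [11, 17, 23]. The new ingredients are a random thinning of the stopping opportunities, whose output has an effective horizon depending only on the accuracy, and a tower of such thinnings. The thinning uses threshold rules of the kind familiar from prophet inequalities [20].

(ii) Second, impulse control with a fixed number of interventions is polynomial, and impulse control with unlimited interventions is quasi-polynomial (Theorem 5.1). The algorithm also produces an $\varepsilon$-optimal strategy. This step combines (i) with the geometric convergence of iterated optimal stopping, due to Hanouzet and Joly [15].

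(iii) Third, the exponent in (ii) is optimal (Theorem 5.2). In particular, no algorithm based on evaluating the data solves the unlimited problem with polynomial work. The proof hides a small reward at the end of a sequence of decisions, as in the lower bound of [19] for discounted Markov decision processes.

These are results about complexity. The constants in the exponents are large, and we make no claim of practical efficiency. Unlike [7], we assume bounded data and a compact set of impulses.

## 2. Problem Formulation and Main Results

### 2.1. Problem formulation

**Filtration.** Fix $T>0$. Let $W$ be a Brownian motion and $\mu$ an independent Poisson random measure with intensity $dt\,\rho(dz)$. Write $\tilde\mu$ for the compensated measure. The filtration is generated by $W$, $\mu$ and an independent source of random numbers. Let $Z\subset\mathbb R^n$ be a compact set of permitted impulses.

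**Definition 2.1.** Let $r\in\{0,1,\dots,\infty\}$. A *control with budget $r$* is a sequence of at most $r$ pairs $(\tau_i,\xi_i)$ such that

1. the $\tau_i$ are nondecreasing stopping times with values in $[t,T]\cup\{\infty\}$, and almost surely finitely many of them are finite;
2. each $\xi_i$ is $\mathcal F_{\tau_i}$-measurable with values in $Z$.

The controlled state is

$$X_s=x+\int_t^s b(X_u,u)\,du+\int_t^s\sigma(X_u,u)\,dW_u+\int_t^s\!\!\int j(X_{u-},u,z)\,\tilde\mu(du,dz)+\sum_{\tau_i\le s}\xi_i. \tag{2.1}$$

The value of the impulse control problem is

$$V_r(x,t)=\inf\ \mathbb E\Big[\int_t^T f(X_s,s)\,ds+g(X_T)+\sum_{\tau_i\le T}B(\xi_i,\tau_i)\Big], \tag{2.2}$$

where the infimum runs over controls with budget $r$. Thus $V_0$ is the cost of never intervening, and $V_\infty$ corresponds to the problem of [7]. For the uncontrolled process, the value of the optimal stopping problem is

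$$V_{\rm stop}(x,t)=\inf_{t\le\tau\le T}\mathbb E\Big[\int_t^\tau f(X_s,s)\,ds+\psi(X_\tau,\tau)\Big]. \tag{2.3}$$

**Work.** A *query* is one evaluation of $f$, $g$, $\psi$ or $B$, or one sample of the Euler increment

$$b(x,t)\Delta+\sigma(x,t)(W_{t+\Delta}-W_t)+\int_t^{t+\Delta}\!\!\int j(x,t,z)\,\tilde\mu(du,dz) \tag{2.4}$$

at a chosen $(x,t,\Delta)$. Queries, operations on real numbers, uniform random numbers, and additions or copies of states count one unit each. The *work* of a randomized procedure is its expected number of units, maximized over its input state. If a query takes time polynomial in $n$, then the expected running time is at most the work times a polynomial in $n$.

**Main result.** Put

$$r_\varepsilon=\min\{r,\log_2(1/\varepsilon)\}.$$

Problem (2.3) can be solved to accuracy $\varepsilon$ with work $(\Lambda/\varepsilon)^C$. For impulse sets with polynomial covering numbers, the worst-case work for problem (2.2) is $(\Lambda/\varepsilon)^{\Theta(r_\varepsilon)}$. The proof has three parts.

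- We give a polynomial algorithm for stopping a general Markov chain (Theorem 4.1).
- We apply it to (2.3) and, by iteration, to (2.2) (Theorem 5.1).
- We prove the matching lower bound (Theorem 5.2).

### 2.2. Outstanding assumptions

Fix $L\ge0$, $K>0$, $H>0$ and $\Lambda\ge1$.

**Assumption 1 (Coefficients).** Write $\beta=(b,\sigma,j)$ and $\|\beta\|^2=|b|^2+\operatorname{tr}(\sigma\sigma^T)+\int|j|^2\rho(dz)$. Then

$$\|\beta(x,t)\|\le\Lambda,\qquad \|\beta(x,t)-\beta(y,s)\|\le L|x-y|+\Lambda|t-s|^{1/2}.$$

**Assumption 2 (Costs).** Each function $\phi\in\{f,g,\psi,B\}$ takes values in $[0,\Lambda]$ and satisfies

$$|\phi(x,t)-\phi(y,s)|\le\Lambda\big(|x-y|+|t-s|^{1/2}\big).$$

**Assumption 3 (Fixed cost).** $B\ge K$ and $V_0\le H$.

**Assumption 4 (Impulses).** For each $\eta>0$ we are given a set $Z_\eta\subset Z$ of $m(\eta)$ points such that every point of $Z$ is within $\eta$ of $Z_\eta$.

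Assumptions 3 and 4 are used only for (2.2). The parameter $\Lambda$ may grow with $n$, and in high-dimensional models it is typically a power of $n$. The number $m(\eta)$ is polynomial in $n$ and $1/\eta$ if $Z$ is a fixed finite set or a bounded set of fixed dimension. The same holds if each impulse changes one coordinate by a bounded amount.

**Notations.**

- In Section 4, $C$ denotes absolute constants. Elsewhere $C$ may depend on $T,L,K,H$. It never depends on $n$, $\Lambda$, $r$ or $\varepsilon$.
- A *sampler* for a function $U$ is a randomized procedure that, given $y$, returns a random number with mean $U(y)$. Its *variance* is the supremum over $y$ of the variance of this number.
- Different runs of a procedure are independent. Averaging $M$ runs of a sampler therefore divides its variance by $M$.

## 3. Dynamic Programming and Some Preliminary Results

### 3.1. Discrete models

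A *model* $(P,c,h)$ consists of the following data:

- a measurable space $\mathcal S$ with a set $\mathcal S_0$ of terminal states;
- a Markov kernel $P$ from $\mathcal S\setminus\mathcal S_0$ to $\mathcal S$;
- a running cost $c$ and a stopping cost $h$, both bounded, measurable and nonnegative.

We require a bounded function $\ell:\mathcal S\to\{0,1,\dots\}$ that decreases strictly at each transition. The model has *horizon* $N$ if $\ell\le N$.

Let $(Y_s)$ be the chain. Stopping times may use independent random numbers, and they never exceed the hitting time of $\mathcal S_0$. The value is

$$v(y)=\inf_\tau\mathbb E_y\Big[\sum_{s<\tau}c(Y_s)+h(Y_\tau)\Big].$$

The discrete DPP states that

$$v=\min\{h,Q\},\qquad Q=c+Pv\ \text{ off }\mathcal S_0,\qquad Q=h\ \text{ on }\mathcal S_0. \tag{3.1}$$

We call $Q$ the *continuation value*.

A *call* to the model at $y$ tells whether $y$ is terminal. It also returns, as requested, a sample of $P(y,\cdot)$ or an unbiased estimate of $c(y)$ or $h(y)$ with variance at most $1$.

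**Residual models.** A *subsolution* is a bounded measurable function $U$ such that $U\le h$ everywhere and $U\le c+PU$ off $\mathcal S_0$. Induction on $\ell$ gives $U\le v$. For $d>0$, the *residual model* of $U$ at scale $d$ is

$$\Big(P,\ \frac{c+PU-U}{d},\ \frac{h-U}{d}\Big).$$

By (3.1), its value is $(v-U)/d$ and its continuation value is $(Q-U)/d$.

**Thinned models.** Let $p:\mathcal S\to[0,1]$ be measurable, with $p=1$ on $\mathcal S_0$. Mark each visit of the chain to a state $y$ independently with probability $p(y)$. Let $\varrho$ be the first marked time $s\ge1$. The *thinned model* $(P',c',h)$ is defined on the same state space by

$$P'U(y)=\mathbb E_yU(Y_\varrho),\qquad c'(y)=\mathbb E_y\sum_{s<\varrho}c(Y_s).$$

Thinning with $p$ and then with $p'$ is the same as thinning once with $pp'$. Optional stopping and conditioning on the first step give, for bounded $U$,

$$c'+P'U-U=\mathbb E_{\,\cdot}\sum_{s<\varrho}(c+PU-U)(Y_s), \tag{3.2}$$

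$$c'+P'U=c+P\big[pU+(1-p)(c'+P'U)\big]. \tag{3.3}$$

By (3.2), a subsolution remains a subsolution after thinning. In particular, the value $v'$ and the continuation value $Q'$ of the thinned model satisfy $Q'\ge v'\ge v$. Also by (3.2), thinning commutes with taking residual models.

### 3.2. Preliminary results

Divide $[t,T]$ into $N$ steps of length $\Delta\le1$, with grid times $t_i$. Let $P$ be the kernel of the Euler chain with increments (2.4), on the states $(x,t_i)$. The states with $t_i=T$ are terminal. Put

$$\mathcal Mu(x,t_i)=\min_{\xi\in Z_\eta}\{B(\xi,t_i)+u(x+\xi,t_i)\}.$$

For bounded $u\ge0$, let $\mathcal Tu$ be the value of the model with running cost $\Delta f$ whose stopping cost is $\mathcal Mu$ before time $T$ and $\min\{g,\mathcal Mu\}$ at time $T$.

Let $\bar V_0$ be the cost of the uncontrolled Euler chain, and set $\bar V_l=\mathcal T\bar V_{l-1}$. By the discrete DPP, $\bar V_l$ is the optimal cost of the Euler chain with at most $l$ impulses from $Z_\eta$. Let $\bar V_{\rm stop}$ be the value of the model $(P,\Delta f,\psi)$.

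**Lemma 3.1.** *For $1\le l<\infty$,*

$$|V_l-\bar V_l|\le C\Lambda^2l\,(\sqrt\Delta+\eta),\qquad |V_0-\bar V_0|+|V_{\rm stop}-\bar V_{\rm stop}|\le C\Lambda^2\sqrt\Delta .$$

*If a strategy for the Euler chain driven by $(W,\mu)$ is applied to $X$, then its cost changes by at most the corresponding amount.*

The proof is standard and is given in the Appendix. The next lemma follows the argument of Hanouzet and Joly [15].

**Lemma 3.2.** *For $l\le r\le\infty$,*

$$0\le V_l-V_r\le(H+K)\Big(\frac H{H+K}\Big)^l.$$

*Proof.* Let $\kappa=K/(H+K)$. By Lemma 3.1, $\bar V_0\le H+K$ when $\Delta$ is small. Then $\kappa\bar V_0\le K$, so $\kappa\bar V_0$ is a subsolution of the model that defines $\mathcal T0$. Hence $\mathcal T0\ge\kappa\bar V_0\ge\kappa\mathcal Tu$ for every $u$.

The map $\mathcal T$ is monotone and concave. Therefore $u'\ge(1-\delta)u$, with $\delta\in[0,1]$, implies

$$\mathcal Tu'\ge(1-\delta)\mathcal Tu+\delta\,\mathcal T0\ge\big(1-(1-\kappa)\delta\big)\mathcal Tu .$$

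For finite $r$, start from $u=\bar V_0$, $u'=\bar V_{r-l}$ and $\delta=1$, and iterate $l$ times. This gives $\bar V_l-\bar V_r\le(1-\kappa)^l(H+K)$. Now let $\Delta,\eta\to0$.

Finally, $V_r\to V_\infty$ as $r\to\infty$. Indeed, discarding all impulses after the $r$-th raises the cost of a control by at most $\Lambda(T+1)\mathbb P(\tau_{r+1}\le T)$. ∎

## 4. Optimal Stopping in Polynomial Time

**Theorem 4.1 (Optimal Stopping).** *There is an absolute constant $C$ with the following property. Given calls to any model of horizon $N\ge2$ with $c,h\le1$, and given $\varepsilon\in(0,1/2)$, one can construct a sampler whose mean is within $\varepsilon$ of $v$ at every state. Its variance is at most $\varepsilon^2$ and its work is at most $(N/\varepsilon)^C$, with each call counted as one unit.*

The proof replaces the horizon by a weaker quantity that thinning can reduce. We say that a model has *size* $N$, for an integer $N\ge2$, if

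$$\mathbb E_y\tau\le N\Big(1+\mathbb E_y\sum_{s<\tau}c(Y_s)\Big)\quad\text{for all states }y\text{ and all stopping times }\tau. \tag{4.1}$$

A model of horizon $N$ has size $N$. A model is *normalized* if $Q\le1$. In that case $v\le1$, and $c\le1$ off $\mathcal S_0$.

*Step I: Thinning the stopping opportunities*

**Lemma 4.2.** *Let $(P,c,h)$ be a normalized model of size $N$, and let $\eta\in(0,1]$. There is a thinning such that:*

*(a) $Q'\le Q+\eta$;*

*(b) the thinned model has size at most $C\eta^{-2}$;*

*(c) a call to the thinned model can be simulated with $(N/\eta)^C$ calls and operations in expectation.*

The idea is to mark a visit when there is a noticeable risk that an equally cheap opportunity to stop will not return.

*Proof.* Let $R=\lceil9/\eta\rceil$ and $\gamma=1/(5NR)$. The *thresholds* are the numbers $\theta\in\{1/R,2/R,\dots,(R+1)/R\}$. We use three random experiments.

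A *$\theta$-test* at $y$ averages $5NR^3$ estimates of $h(y)$, and passes if the average is at most $\theta$. Let $\pi_\theta(y)$ be the probability of passing. Chebyshev's inequality gives

$$\pi_\theta\le\gamma\ \text{ where } h\ge\theta+1/R,\qquad \pi_\theta\ge1-\gamma\ \text{ where } h\le\theta-1/R. \tag{4.2}$$

An *alarm* at a nonterminal state $y$ forms the average $\hat c$ of $N^2$ estimates of $c(y)$, and rings with probability $\min\{1,\hat c^++2/N\}$. Let $\alpha(y)$ be the overall probability that it rings. Since $\mathbb E|\hat c-c|\le1/N$, $c\le1$ and $N\ge2$,

$$\tfrac13(c+1/N)\le\alpha\le c+3/N. \tag{4.3}$$

A *$\theta$-trial* from $y$ fails if $y$ is terminal or if an alarm at $y$ rings. Otherwise it moves to a state drawn from $P(y,\cdot)$ and performs a $\theta$-test there. If the test passes, the trial succeeds. If not, the trial starts again from the new state. Let $q_\theta(y)$ be the probability of failure, and put $\phi_\theta=(1-\pi_\theta)q_\theta$. Then

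$$q_\theta=\alpha+(1-\alpha)P\phi_\theta\ \text{ off }\mathcal S_0,\qquad q_\theta=1\ \text{ on }\mathcal S_0. \tag{4.4}$$

At a nonterminal state $y$, the mark is drawn as follows. For each threshold $\theta$, perform a $\theta$-test at $y$ and, if it passes, run $R$ independent $\theta$-trials from $y$. Mark the visit if any trial fails.

Put $p_\theta=\pi_\theta\big(1-(1-q_\theta)^R\big)$. The marking probability satisfies

$$\max_\theta p_\theta\le p\le R\sum_\theta\pi_\theta q_\theta. \tag{4.5}$$

Since $1-(1-q)^R\ge Rq(1-q)^R$, we also have

$$(1-p_\theta)q_\theta=\phi_\theta+\pi_\theta q_\theta(1-q_\theta)^R\le\phi_\theta+p_\theta/R. \tag{4.6}$$

*Proof of (a).* Let $\tilde v=pv'+(1-p)Q'$. By (3.3), $Q'=c+P\tilde v$ off $\mathcal S_0$. Since $\tilde v=Q'-p(Q'-h)^+$, we have

$$\tilde v\le Q',\qquad \tilde v\le p_\theta h+(1-p_\theta)Q'. \tag{4.7}$$

We prove by induction on $\ell$ that

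$$\tilde v\le\theta+6/R+5\phi_\theta\ \text{ for every threshold }\theta,\qquad \tilde v\le v+9/R. \tag{4.8}$$

The second inequality implies $\tilde v\le2$.

At a terminal state, $\tilde v=v=h\le1$. If $h\le\theta+1/R$, the first inequality is clear. Otherwise $5\phi_\theta\ge5(1-\gamma)\ge1$ by (4.2).

Now let $y$ be nonterminal, and assume (4.8) at all states with smaller $\ell$. A convex combination of the two available bounds on $P\tilde v$ gives

$$P\tilde v\le(1-\alpha)(\theta+6/R+5P\phi_\theta)+2\alpha .$$

By (4.3) and (4.4),

$$Q'\le\theta+6/R+5q_\theta+c-3\alpha\le\theta+6/R+5q_\theta-1/N .$$

If $h(y)>\theta+1/R$, then $5\pi_\theta q_\theta\le5\gamma\le1/N$. Hence $\tilde v\le Q'\le\theta+6/R+5\phi_\theta$.

If $h(y)\le\theta+1/R$, then (4.7) and (4.6) give

$$\tilde v\le\theta+\frac1R+(1-p_\theta)\Big(\frac5R+5q_\theta\Big)\le\theta+\frac6R+5\phi_\theta .$$

This proves the first inequality in (4.8) at $y$.

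For the second, suppose first that $v(y)=h(y)$, so that $h(y)\le1$. Choose a threshold $\theta\in[h(y)+1/R,\,h(y)+2/R)$. Then $\phi_\theta(y)\le\gamma$ by (4.2), and so

$$\tilde v(y)\le h(y)+8/R+5\gamma\le v(y)+9/R.$$

If instead $v(y)=Q(y)$, then $\tilde v\le c+P\tilde v\le c+Pv+9/R=v+9/R$ at $y$.

Thus (4.8) holds, and $Q'=c+P\tilde v\le Q+9/R\le Q+\eta$ off $\mathcal S_0$. On $\mathcal S_0$ we have $Q'=Q$.

*Proof of (b).* By (4.4),

$$\pi_\theta q_\theta=q_\theta-\phi_\theta\le\alpha+P\phi_\theta-\phi_\theta\quad\text{off }\mathcal S_0.$$

Let $\tau$ be a stopping time, and put $J=\mathbb E_y\sum_{s<\tau}c(Y_s)$. Optional stopping, the bounds $0\le\phi_\theta\le1$, (4.3) and (4.1) give

$$\mathbb E_y\sum_{s<\tau}(\pi_\theta q_\theta)(Y_s)\le1+J+\frac3N\,\mathbb E_y\tau\le4(1+J).$$

Let $\tau'$ be a stopping time of the thinned chain, and let $\tau$ be the corresponding time of the original chain. The expected running cost of $\tau'$ in the thinned model is then $J$. Moreover, $\tau'$ is the number of marked times in $\{1,\dots,\tau\}$, and the event $\{s\le\tau\}$ is determined before the mark at time $s$ is drawn. By (4.5),

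$$\mathbb E_y\tau'=\mathbb E_y\sum_{1\le s\le\tau}p(Y_s)\le1+4R(R+1)(1+J).$$

This proves (b).

*Proof of (c).* By (4.3), a trial lasts at most $3N$ steps in expectation. So drawing one mark takes $(NR)^C$ calls and operations in expectation.

By (a), $c'\le Q'\le2$. Hence $\mathbb E_y\varrho\le3N$ by (4.1), and the Markov property gives

$$\mathbb E_y\varrho^2\le2\,\mathbb E_y\sum_{s<\varrho}\mathbb E_{Y_s}\varrho\le18N^2 .$$

Running the chain up to time $\varrho$ gives a sample of $P'(y,\cdot)$. Summing fresh estimates of $c$ along this run gives an unbiased estimate of $c'(y)$ with variance at most $CN^2$. Averaging $CN^2$ runs reduces the variance to $1$. Estimates of $h$ come from the original model. ∎

*Step II: Models of bounded size*

Next we solve a model of bounded size to constant accuracy. The output must satisfy the running inequality of a subsolution exactly, because errors in that inequality would add up over the steps.

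**Lemma 4.3.** *Let $(P,c,h)$ be a normalized model of size $N$. There is a function $G$ such that*

$$|G-v|\le\tfrac1{16},\qquad G\le c+PG\ \text{ off }\mathcal S_0 .$$

*It has a sampler of variance at most $1$ whose number of calls and operations depends only on $N$.*

*Proof.* Choose integers $J$ and $M$, depending only on $N$, such that

$$\frac{6N(1+\log J)}{J}+\frac{4J}{\sqrt M}\le\frac1{16}.$$

Put $v^0=-1$. For $l\ge1$, put $v^l=\min\{h,c+Pv^{l-1}\}$ off $\mathcal S_0$ and $v^l=h$ on $\mathcal S_0$. Then $-1\le v^l\le v$, and

$$v^l(y)=\min_{\tau\le l}\mathbb E_y\Big[\sum_{s<\tau}c(Y_s)+h(Y_\tau)1_{\{\tau<l\}}-1_{\{\tau=l\}}\Big].$$

The optimal $\tau$ has expected running cost at most $2$. By (4.1), $\mathbb P_y(\tau=l)\le3N/l$. Since $v\le\min\{h,1\}$ and $v\le c+Pv$, it follows that

$$v^l\ge v-2\,\mathbb P_y(\tau=l)\ge v-6N/l. \tag{4.9}$$

Put $G^0=-1$, and define $G^l$ as the mean of the following sampler. At a terminal state, return an estimate of $h$. At any other state $y$, return the smaller of two averages:

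- the average of $M$ estimates of $h(y)$;
- the average of $M$ independent copies of an estimate of $c(y)$ plus a sample of $G^{l-1}$ at a state drawn from $P(y,\cdot)$.

Suppose that $|G^{l-1}|\le2$ and that its sampler has variance at most $1$. Off $\mathcal S_0$, the output then differs from $\min\{h,c+PG^{l-1}\}$ by at most $4/\sqrt M$ in $L^2$. By Jensen's inequality its mean does not exceed this minimum.

Induction now shows, for $1\le l\le J$, that the sampler has variance at most $1$ and that

$$v^l-4l/\sqrt M\le G^l\le v^l,\qquad G^l\le c+PG^{l-1}\ \text{ off }\mathcal S_0 .$$

Let $G=J^{-1}\sum_{l=1}^JG^l$. By (4.9), $|G-v|\le1/16$. Also $G^J\ge v-1/16\ge G^0$, so

$$G\le c+PG+J^{-1}P(G^0-G^J)\le c+PG .$$

Averaging one sample of each $G^l$ gives the required sampler. ∎

*Step III: Halving the error*

**Proposition 4.4.** *Let $(P,c,h)$ be a model of horizon $N\ge2$ with $c,h\le1$. Suppose that $Q\le v+2^{-\bar k}/8$ for an integer $\bar k\ge0$. Then for each $k\le\bar k$ there is a subsolution $U_k\ge v-2^{-k}$. It has a sampler of variance at most $4^{-k}$ and work at most $N^C2^{Ck}$.*

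To construct $U_{k+1}$, we thin the model several times, using more accurate subsolutions as the model becomes smaller. The accurate subsolutions are expensive, but they are then sampled only a few times.

*Proof.* Take $U_0=0$. Suppose that $U_0,\dots,U_k$ have been constructed, with $k<\bar k$. Let $w_j\ge1$ be the largest work among the samplers of $U_0,\dots,U_j$.

*The tower of thinnings.* Put $a_0=k$ and $a_{i+1}=\lfloor a_i/2\rfloor$. Let $I\ge1$ be the first index with $a_{I-1}=0$. Thus $a_0>\dots>a_{I-1}=a_I=0$. Put

$$d_i=2^{1-k+a_i},\qquad \eta_i=4^{-a_i}/32,\qquad\text{so that}\qquad\sum_{i<I}d_i\eta_i\le2^{-k}/8 .$$

We construct models $\mathcal P_i=(P_i,c_i,h)$ for $0\le i\le I$. The model $\mathcal P_0$ is the given one, and each later model is a thinning of the previous one. Their continuation values will satisfy

$$v\le Q_i\le v+2^{-k}/8+\sum_{i'<i}d_{i'}\eta_{i'}\le v+2^{-k}/4. \tag{4.10}$$

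This holds for $i=0$ by hypothesis.

Given $\mathcal P_i$, let $\mathcal R_i$ be its residual model for the subsolution $U_{k-a_i}$ at scale $d_i$. By (4.10), $Q_i-U_{k-a_i}\le d_i$, so $\mathcal R_i$ is normalized. If $i<I$, apply Lemma 4.2 to $\mathcal R_i$ with accuracy $\eta_i$, and call the result $\mathcal R_i'$. Define $\mathcal P_{i+1}$ by thinning $\mathcal P_i$ with the same marking probabilities. Thinning commutes with residuals, so $Q_{i+1}\le Q_i+d_i\eta_i$. This gives (4.10) for $i+1$.

*Sizes.* Let $D=U_{k-a_{i+1}}-U_{k-a_i}$. Then $|D|\le d_i/2$. The costs $(c',h')$ of $\mathcal R_i'$ and $(c'',h'')$ of $\mathcal R_{i+1}$ are related by

$$d_{i+1}c''=d_ic'+P_{i+1}D-D,\qquad d_{i+1}h''=d_ih'-D. \tag{4.11}$$

For every stopping time of their common chain, optional stopping gives

$$\mathbb E\sum_{s<\tau}c'(Y_s)\le\mathbb E\sum_{s<\tau}c''(Y_s)+1.$$

By Lemma 4.2(b), $\mathcal R_{i+1}$ therefore has size

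$$N_{i+1}\le C\,16^{a_i}. \tag{4.12}$$

The model $\mathcal R_0$ has size $N_0=N$. The size of $\mathcal R_I$ is an absolute constant.

*The next subsolution.* Write $\mathcal R_I=(P_I,c_*,h_*)$, and let $G$ be the function that Lemma 4.3 provides for it. Put $\tilde G=c_*+P_IG$ off $\mathcal S_0$ and $\tilde G=G$ on $\mathcal S_0$. Define

$$U=U_k+d_IG,\qquad \tilde U=U_k+d_I\tilde G.$$

Then $U\le\tilde U$ everywhere, and $\tilde U=c_I+P_IU$ off $\mathcal S_0$.

The model $\mathcal P_I$ is a thinning of $\mathcal P_0$, with some marking probability $p$. By (3.3),

$$\tilde U=c+P\big[pU+(1-p)\tilde U\big]\le c+P\tilde U\quad\text{off }\mathcal S_0. \tag{4.13}$$

The function $\tilde G$ is within $1/16$ of the continuation value of $\mathcal R_I$. Since $d_I=2^{1-k}$, this means $|\tilde U-Q_I|\le2^{-k}/8$. Now set

$$U_{k+1}=\tilde U-\tfrac38\,2^{-k}.$$

By (4.10), $v-2^{-k-1}\le U_{k+1}\le v\le h$. Together with (4.13), this shows that $U_{k+1}$ is a subsolution of the original model with the required accuracy.

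One sample of $U_k$ and a bounded number of calls to $\mathcal R_I$ give an unbiased estimate of $U_{k+1}$ with variance at most $C4^{-k}$. A bounded number of repetitions reduces the variance to $4^{-k-1}$.

*Work.* Let $s_i$ be the work of one call to $\mathcal R_i$. Then $s_0\le C$. A call to $\mathcal R_i'$ has work at most $(N_i/\eta_i)^Cs_i$, by Lemma 4.2(c). Here and below, expected costs multiply because the work of each subroutine is bounded uniformly in its input.

By (4.11), a bounded number of calls to $\mathcal R_i'$ and samples of $D$ give unbiased estimates of $c''$ and $h''$. Their variance is at most $C(d_i/d_{i+1})^2\le C4^{a_i}$. Averaging, we obtain

$$s_{i+1}\le C4^{a_i}\Big[(N_i/\eta_i)^Cs_i+w_{k-a_{i+1}}\Big].$$

The size $N_i$ does not multiply the last term.

For $i\ge1$, (4.12) and $a_{i-1}\le2a_i+1$ give $N_i/\eta_i\le2^{C(a_i+1)}$. Consequently

$$s_1\le N^C2^{C(k+1)}+2^{C(a_0+1)}w_{k-a_1},\qquad s_{i+1}\le2^{C(a_i+1)}\big(s_i+w_{k-a_{i+1}}\big)\quad(i\ge1).$$

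Because the $a_i$ decrease geometrically,

$$\sum_{i\le i'<I}(a_{i'}+1)\le3(a_i+1)\le6(a_{i+1}+1).$$

Unrolling the recursion therefore gives

$$s_I\le N^C2^{C(k+1)}+\sum_{i=1}^I2^{C(a_i+1)}w_{k-a_i}.$$

Since $w_{k+1}\le C(s_I+w_k)$, there is an absolute constant $C_1$ such that

$$w_{k+1}\le N^{C_1}2^{C_1(k+1)}+\sum_{a=0}^k2^{C_1(a+1)}w_{k-a}.$$

Let $A=2^{C_1+2}$. If $w_j\le N^{C_1}A^j$ for all $j\le k$, then

$$w_{k+1}\le N^{C_1}A^{k+1}\Big(4^{-k-1}+\sum_{a\ge0}4^{-a-1}\Big)\le N^{C_1}A^{k+1}.$$

As $w_0=1$, the induction is complete. ∎

*Proof of Theorem 4.1.* We slow the chain down so that Proposition 4.4 applies. Let $\bar k$ be the least integer with $2^{-\bar k}\le\varepsilon/2$. Put $\gamma=2^{-\bar k}/16$ and $N^\flat=\lceil2N/(\gamma\varepsilon)\rceil$.

The slowed model has states $(y,l)$ with $0\le l\le N^\flat$. A state is terminal if $y\in\mathcal S_0$ or $l=0$. At each step $l$ decreases by one. With probability $\gamma$ the coordinate $y$ moves according to $P$, and otherwise it stays fixed. The running cost is $\gamma c$ and the stopping cost is $h$. Denote the value and continuation value by $v^\flat$ and $Q^\flat$.

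The function $v$ is a subsolution of the slowed model, so $v\le v^\flat$. Conversely, stop as soon as $v=h$ or $l=0$. Until then, the accumulated cost plus $v$ is a martingale. The cost of this rule thus exceeds $v$ by at most the probability that fewer than $N$ moves occur in $N^\flat$ steps. By Markov's inequality,

$$v(y)\le v^\flat(y,N^\flat)\le v(y)+\frac{N}{\gamma N^\flat}\le v(y)+\frac\varepsilon2 .$$

Continuing for one step and then stopping shows that $Q^\flat\le h+2\gamma$. Hence $Q^\flat\le v^\flat+2^{-\bar k}/8$. Proposition 4.4 applies, and the sampler of $U_{\bar k}(\cdot,N^\flat)$ has the required properties. ∎

## 5. Complexity of Impulse Control

### 5.1. The upper bound

**Theorem 5.1 (Algorithms for Jump Diffusions).** *Under Assumptions 1–4, let $\varepsilon\in(0,1/2)$ and $1\le r\le\infty$. For every $(x,t)$:*

*(a) $V_{\rm stop}(x,t)$ can be estimated with root mean square error at most $\varepsilon$ and work at most $(\Lambda/\varepsilon)^C$.*

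*(b) $V_r(x,t)$ can be estimated with root mean square error at most $\varepsilon$ and work at most*

$$(m\Lambda/\varepsilon)^{Cr_\varepsilon},\qquad m=m\big((\varepsilon/\Lambda)^C\big).$$

*(c) In each case, the same work suffices to execute an admissible strategy whose expected cost is within $\varepsilon$ of the value.*

*Proof.* Put $\Lambda_1=\Lambda(T+2)$.

(a) Choose $N\le(\Lambda/\varepsilon)^C$ so that the error in Lemma 3.1 is at most $\varepsilon/3$. Apply Theorem 4.1 to the Euler model, with its costs divided by $\Lambda_1$ and with accuracy $\varepsilon/(3\Lambda_1)$.

(b) By Lemma 3.2, there is a finite $l\ge1$ such that

$$l\le r,\qquad l\le Cr_\varepsilon,\qquad V_l-V_r\le\varepsilon/3.$$

Choose $N\le(\Lambda/\varepsilon)^C$ and $\eta=(\varepsilon/\Lambda)^C$ so that the error in Lemma 3.1 is at most $\varepsilon/3$. Write $m=m(\eta)$.

Fix $\delta\in(0,1/2)$. We claim that for each $k\le l$ there is a sampler whose mean $u_k$ satisfies $|u_k-\bar V_k|\le2k\delta$. Its standard deviation is at most $\delta/m$, and its work is at most $(mN\Lambda/\delta)^{C(k+1)}$.

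For $k=0$, use ordinary Monte Carlo.

For $k\ge1$, consider the stopping cost of the model that defines $\mathcal T\bar V_{k-1}$. It takes values in $[0,\Lambda_1]$, and at each state it involves $m$ values of $\bar V_{k-1}$. Replace each of them by a sample of $u_{k-1}$, and truncate the result to $[0,\Lambda_1]$. This defines a bounded sampler. Its mean $h$ differs from the true stopping cost by at most $2(k-1)\delta+\delta$, at every state.

The value of a stopping problem is $1$-Lipschitz in its stopping cost for the supremum norm. Apply Theorem 4.1 to $(P,\Delta f/\Lambda_1,h/\Lambda_1)$ with accuracy $\delta/(m\Lambda_1)$, and multiply the output by $\Lambda_1$. This adds at most $\delta$ to the error and multiplies the work by at most $(mN\Lambda/\delta)^C$. The claim follows.

Taking $k=l$ and $\delta=\varepsilon/(9l)$ proves (b).

(c) Run the Euler chain with the observed noise $(W,\mu)$. At a state with $k\ge1$ impulses remaining, the DPP expresses $\bar V_k$ as the minimum of $m+1$ numbers:

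- $\Delta f+P\bar V_k$, replaced by $g$ at time $T$;
- $B(\xi,t_i)+\bar V_{k-1}(x+\xi,t_i)$, for $\xi\in Z_\eta$.

Use the claim and averaging to estimate each number with root mean square error at most $\delta'$. Take the action with the smallest estimate. The true number for this action exceeds the minimum by at most $2(m+1)\delta'$ in expectation.

There are at most $N+l+1$ decisions. By the DPP, the sum of their expected excesses is the excess of the Euler cost over $\bar V_l$. Choose $\delta'$ so that this sum is at most $\varepsilon/3$. Then $1/\delta'$ is polynomial in $m$, $N$ and $1/\varepsilon$, so the work bound keeps its form.

Apply the same impulses to $X$. By Lemmas 3.1 and 3.2, the cost is at most $V_r+2\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/2$ gives the statement. The stopping problem is treated in the same way, with two actions. ∎

### 5.2. The lower bound

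**Theorem 5.2 (Lower Bound).** *Let $T=K=1$ and $H=5$. Let $\varepsilon\le20^{-4}$, $\Lambda\ge\log_2(1/\varepsilon)$ and $1\le r\le\infty$. Put*

$$k=\min\big\{r,\lfloor\tfrac14\log_2(1/\varepsilon)\rfloor\big\}.$$

*There is a family of problems in dimension $k+2$ that satisfy Assumptions 1–4, with constant coefficients and $m(\eta)\le k(2+1/\eta)$, and that differ only in $g$. Any algorithm that estimates $V_r(0,0)$ with root mean square error at most $\varepsilon$ on the whole family must, on one of its members, evaluate $g$ at least*

$$\tfrac78(\Lambda/\varepsilon)^{k/2}\ \ge\ \tfrac78(\Lambda/\varepsilon)^{r_\varepsilon/16}$$

*times in expectation.*

*Proof. Step 1: the problems.* Write the state as $(y,z,x)\in\mathbb R\times\mathbb R\times\mathbb R^k$. The coordinates $y$ and $z$ move as independent Poisson processes of rate $k$. The coordinate $x$ moves only by impulses. The set $Z$ consists of the vectors $(0,0,\lambda e_i)$ with $1\le\lambda\le2$ and $i\le k$, and $B\equiv1$.

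Put $\delta=\sqrt\varepsilon$ and

$$\chi=(1-|z|)^+\,\max_{i\le k}\,\min\{1,\,(1-x_i)^+,\,(y-i+1)^+\}.$$

Define

$$f=2k\chi,\qquad g_0=2\chi+\delta,\qquad g_w=g_0-\big(\delta-\tfrac\Lambda2|x-w|_\infty\big)^+ .$$

Here $w$ runs over a grid of spacing $4\delta/\Lambda$ in $[1,2]^k$. The sets $\{g_w\ne g_0\}$ are disjoint. Since $\Lambda\ge16$, their number is at least

$$\big(\Lambda/(4\delta)\big)^k\ge(\Lambda/\varepsilon)^{k/2}.$$

The function $\chi$ is $2$-Lipschitz, and $\Lambda\ge4k$. So Assumptions 1 and 2 hold. The process $z$ spends expected time at most $1/k$ at each site it visits. From any initial state, therefore,

$$V_0\le2\sum_{i\ge0}(1-|z+i|)^++3\le5.$$

This is Assumption 3.

*Step 2: the values.* Start at the origin. Let $\zeta$ be the first jump time of $z$. For $i\le k$, call the $i$-th jump of $y$ *request $i$* if it occurs before $\zeta\wedge1$. Call that request *answered* once $x_i\ge1$. Along any controlled path $\chi\in\{0,1\}$. It equals $1$ exactly when $z$ has not jumped and some request is unanswered. Let $\nu$ be the number of requests.

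Take any control, and let $u$ be the number of requests that are never answered. The control uses at least $\nu-u$ impulses.

Suppose $u\ge1$. Then $\chi=1$ from the first such request until $\zeta\wedge1$. The other $u-1$ requests arrive during this period. The period ends either with a jump of $z$ or with $\chi_1=1$. In every case,

$$u\le\int_0^1\chi_{s-}\,(dy_s+dz_s)+\chi_1 .$$

Taking expectations gives $\mathbb Eu\le\mathbb E\int_0^1f\,ds+\mathbb E\chi_1$. Hence every control costs at least $\mathbb E\nu+\delta$ when the terminal cost is $g_0$.

For the terminal cost $g_w$, answer each request $i$ immediately with the impulse $w_ie_i$. This uses at most $k\le r$ impulses and keeps $\chi=0$. On the event $\{\nu=k\}$ it ends at $x=w$. Its cost is therefore at most

$$\mathbb E\nu+\delta-\delta\,\mathbb P(\nu=k).$$

With probability at least $1/2$, the process $y+z$ has at least $k$ jumps in $[0,1]$. Independently, its first $k$ jumps all belong to $y$ with probability $2^{-k}$. So the values for $g_0$ and $g_w$ differ by at least

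$$\delta\,2^{-k-1}\ge\tfrac12\varepsilon^{3/4}\ge10\varepsilon .$$

*Step 3: counting queries.* On each problem, the algorithm is within $4\varepsilon$ of the value with probability at least $15/16$. Run it on $g_0$ and on $g_w$ with the same randomness. The outputs must differ with probability at least $7/8$. They can differ only if the run on $g_0$ evaluates $g$ in the set $\{g_w\ne g_0\}$.

These sets are disjoint. Summing over $w$ shows that the run on $g_0$ makes at least $\frac78(\Lambda/\varepsilon)^{k/2}$ evaluations in expectation. Finally, $k\ge r_\varepsilon/8$. ∎

Combining the two bounds gives the main result.

**Theorem 5.3 (Complexity of Impulse Control).** *Let $T=K=1$ and $H=5$, and fix $L\ge0$. Let $\varepsilon\le20^{-4}$, $\Lambda\ge\log_2(1/\varepsilon)$ and $1\le r\le\infty$. Consider all problems, in all dimensions, that satisfy Assumptions 1–4 with $m(\eta)\le(\Lambda/\eta)^2$ for $\eta\le1$. The least worst-case work needed to estimate $V_r$ with root mean square error $\varepsilon$ on this class lies between*

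$$\tfrac78(\Lambda/\varepsilon)^{r_\varepsilon/16}\qquad\text{and}\qquad(\Lambda/\varepsilon)^{Cr_\varepsilon}.$$

*In particular, it is polynomial in $\Lambda/\varepsilon$ for each fixed finite budget, and it is $(\Lambda/\varepsilon)^{\Theta(\log(1/\varepsilon))}$ for an unlimited budget.*

## 6. Appendix

### 6.1. Appendix A: Proof of Lemma 3.1

*Proof.* Take a control with budget $l$. Round each intervention time up to the grid, and replace each impulse by a nearest point of $Z_\eta$. The rounded control is admissible.

Let $[s]$ denote the last grid time not exceeding $s$. Let $\bar X$ be the continuous-time Euler process under the rounded control, with coefficients $\beta(\bar X_{[s]},[s])$. Let $A$ and $\bar A$ be the cumulative impulses of the two controls. Put $Y=X-A$ and $\bar Y=\bar X-\bar A$.

Call a grid interval *bad* if its interior contains an original intervention time. There are at most $l$ bad intervals, and on them the two sets of coefficients differ by at most $2\Lambda$. Inside every other interval,

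$$|X_s-\bar X_{[s]}|\le|Y_s-\bar Y_s|+|\bar Y_s-\bar Y_{[s]}|+l\eta .$$

Also $\mathbb E|\bar Y_s-\bar Y_{[s]}|^2\le C\Lambda^2\Delta$.

Let $e(s)=\mathbb E\sup_{u\le s}|Y_u-\bar Y_u|^2$. The constants in Doob's inequality and the Itô isometry do not depend on the dimension. These two results and Assumption 1 give

$$e(s)\le C\int_t^se(u)\,du+C(\Lambda^2l\Delta+l^2\eta^2).$$

By Gronwall's lemma, $e(T)\le C(\Lambda^2l\Delta+l^2\eta^2)$.

Now compare the costs, using Assumption 2. The bad intervals contribute at most $\Lambda l\Delta$. The remaining running cost and the terminal cost contribute at most $C\Lambda\big(\sqrt{e(T)}+\Lambda\sqrt\Delta+l\eta\big)$. The intervention costs contribute at most $\Lambda l(\eta+\sqrt\Delta)$. The total is at most $C\Lambda^2l(\sqrt\Delta+\eta)$.

Future Euler increments are independent of the present $\sigma$-field. So the infimum of the Euler cost over admissible grid controls is $\bar V_l$. Rounding an arbitrary control bounds $\bar V_l-V_l$. Applying the same estimate to a control that is already rounded bounds $V_l-\bar V_l$, and also proves the assertion about strategies.

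Without impulses, the argument gives $e(T)\le C\Lambda^2\Delta$ and hence the bound for $V_0$. For the stopping problem, round $\tau$ up to a grid time $\bar\tau$. Optional stopping gives $\mathbb E|X_{\bar\tau}-X_\tau|^2\le C\Lambda^2\Delta$, and the same comparison of costs applies. ∎
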